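# Isolated singularities of subcritical polyharmonic systems: Gidas–Spruck asymptotics hold in every order exactly when $n-2m\le 8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $(-\Delta)^mU=|U|^{p-1}U$ with an isolated singularity, for arbitrary $m$ and subcritical $p$. We determine the blow-up rate and the limiting direction of $U$ in every order, without superharmonicity assumptions when $p\ge\frac{n+2}{n-2m+2}$. Above the Serrin exponent, we prove convergence to the homogeneous profile and classify all solutions in $\mathbb R^n\setminus\{0\}$, provided that $m\le4$ or $p\ge\frac{n+2m+8}{n-2m+8}$. The number $8$ is optimal: beyond it, there are log-periodic solutions in all sufficiently high orders. This disproves a conjecture of Andrade and Wei.

## 1. Introduction

Let $m,d\ge1$, $n>2m$ and $1<p<\frac{n+2m}{n-2m}$. A *solution* is a $C^{2m}$ map $U=(u_1,\dots,u_d)$ with all $u_i\ge0$ and
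$$(-\Delta)^mU=F(U):=|U|^{p-1}U. \tag{1}$$
Write $B_r^*=B_r\setminus\{0\}$. A solution in $B_1^*$ is *singular* if it does not extend to a solution in $B_1$. Put
$$N=n-2m,\qquad \gamma=\frac{2m}{p-1},\qquad b=N-\gamma,\qquad \gamma_j=\gamma+2j,\qquad b_j=b+2j .$$
Subcriticality means $b<\gamma$, and $p>n/N$ means $b>0$. The function $|x|^{-\gamma}v(-\ln|x|)$ solves the scalar equation exactly when
$$P(\partial_t)v=v^p,\qquad P(\lambda)=\prod_{j=0}^{m-1}(\gamma_j+\lambda)(b_j-\lambda). \tag{2}$$
When $P(0)>0$ we set $L=P(0)^{1/(p-1)}$, so that $L|x|^{-\gamma}$ is a solution.

### Previous results

* For $m=1$, the cases $p<n/N$, $p=n/N$ and $p>n/N$ are due to Lions [14], Aviles [4] and Gidas–Spruck [7]. Ghergu–Kim–Shahgholian [6] treated systems.
* For $m=2$ and $d=1$, see Soranzo [18]. For $p>n/N$, Yang [20] proved that $|x|^\gamma u\to L$, and Guo–Wei–Zhou [8] constructed non-homogeneous solutions in $\mathbb R^n\setminus\{0\}$.
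* For $m=2$ and general $d$, Andrade–do Ó [1] state a classification in $\mathbb R^n\setminus\{0\}$, and local asymptotics of the norm $|U|$ under the assumption that $U$ is superharmonic.
* For $m=3$ and $d=1$, Andrade–Wei [2] treat solutions with $(-\Delta)^ju\ge0$ for $j<m$. They conjecture the same asymptotics for all $m$. In particular, they conjecture that $|x|^\gamma u\to L$ whenever $p>n/N$.
* For general $m$ and $d=1$, Caristi–Mitidieri–Soranzo [5] treat $p<n/N$ under these sign conditions. For $p>n/N$, Li [13] and Huang–Li–Yang [10] obtain the upper bound $u\le C|x|^{-\gamma}$, the sign conditions near $0$, and asymptotic symmetry. The lower bound and the limit are obtained in [10] only for $m=2$.

### Results

Throughout, $\Lambda$ denotes a unit vector with nonnegative entries. The key condition is
$$m\le4\qquad\text{or}\qquad \gamma-b\le8\quad\Big(\text{equivalently } p\ge\tfrac{n+2m+8}{n-2m+8}\Big). \tag{H}$$
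If $N\le8$, then (H) holds for every $p>n/N$.

**Theorem 1.** Let $U$ be a singular solution in $B_1^*$. The following hold as $x\to0$.

**(a)** If $\frac{n+2}{N+2}\le p<\frac nN$, then $|x|^NU(x)$ converges to a nonzero vector.

**(b)** If $p=\frac nN$, then for some $\Lambda$,
$$|x|^N(-\ln|x|)^{\frac N{2m}}\,U(x)\to\kappa^{\frac N{2m}}\Lambda,\qquad \kappa=\frac{2^{m-2}(m-1)!}{m}\,N^2\prod_{j=1}^{m-1}(n-2j).$$

**(c)** If $p>\frac nN$, then $c|x|^{-\gamma}\le|U|\le C|x|^{-\gamma}$ near $0$ with $c>0$, and $U/|U|\to\Lambda$ for some $\Lambda$. If (H) holds, then $|x|^\gamma U(x)\to L\Lambda$.

**(d)** If $p<\frac{n+2}{N+2}$ and $(-\Delta)^{m-1}u_i\ge0$ for all $i$, then $U(x)=|x|^{-N-k}\big(Y(x/|x|)+o(1)\big)$. Here $k\ge0$ is even, $p(N+k)<n$, and $Y\not\equiv0$ is a polynomial map on the sphere, constant if $k=0$.

**Theorem 2.** Consider solutions in $\mathbb R^n\setminus\{0\}$.

**(a)** If $\frac{n+2}{N+2}\le p\le\frac nN$, the only solution is $0$.

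**(b)** If $p>\frac nN$, every solution has the form $\Lambda u$ with $u$ a radial scalar solution. There is a scalar solution $u_*$ with $|x|^Nu_*\to1$ at infinity.

**(c)** If $p>\frac nN$ and (H) holds, then $u_*$ is unique, and the nonzero solutions are exactly
$$\Lambda L|x|^{-\gamma}\qquad\text{and}\qquad \Lambda\, r^\gamma u_*(rx),\quad r>0.$$

For $b>0$, let $\xi_*$ be the unique positive number with $|P(i\xi_*)|=pP(0)$. Define
$$\Theta(\xi)=\sum_{j=0}^{m-1}\theta_j(\xi),\qquad \theta_j(\xi)=\arctan\frac\xi{b_j}-\arctan\frac\xi{\gamma_j}=\int_{b_j}^{\gamma_j}\frac{\xi\,dx}{\xi^2+x^2}.$$
Then $P(i\xi)=|P(i\xi)|e^{-i\Theta(\xi)}$.

**Theorem 3.** Let $p>n/N$ and $\Theta(\xi_*)>2\pi$. Then there is a positive scalar solution $u=|x|^{-\gamma}v(-\ln|x|)$ in $\mathbb R^n\setminus\{0\}$ with $v$ periodic and nonconstant. It satisfies $(-\Delta)^ju>0$ for $0\le j\le m$. The hypothesis holds in the following cases.

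**(a)** An integer $N\ge9$ and $\gamma\in(\frac N2+4,N)$ are fixed, $n=N+2m$, $p=1+2m/\gamma$, and $m$ is sufficiently large.

**(b)** $(m,n,p)=(100,420,2)$.

**Corollary.** Fix $N$ and $\gamma\in(N/2,N)$. Then $|x|^\gamma|U|\to L$ holds for all singular solutions in all orders $m$ if and only if $2\gamma-N\le8$. In particular, for fixed $N=n-2m$, it holds for all orders and all subcritical $p>n/N$ if and only if $N\le8$.

### What is new

To our knowledge, Theorem 3 gives the first log-periodic solutions of (1) with a subcritical exponent. Parts (b) and (c) of Theorem 1 are new for every $m\ge4$, even when $d=1$.

For $m=2$, Theorem 1(a)–(c) removes the superharmonicity assumption of [1] and gives the limit of the vector $U$ rather than of its norm. Theorem 2(c) completes the list in [1, Theorem 1], which omits $u_*$. Our constant $\kappa=(n-2)(n-4)^2/2$ corrects the one printed in [1] and agrees with the value quoted in [2].

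The restrictions on small $p$ are necessary when $m\ge2$.

* If $N+2<\gamma<N+4$, then $P(0)>0$, and $L|x|^{-\gamma}$ violates the conclusions of Theorems 1(a) and 2(a).
* If $p(N+2)<n$, then $k=2$ occurs in Theorem 1(d). Indeed, let $\Gamma$ be the fundamental solution of $(-\Delta)^m$. For small $\varepsilon$, monotone iteration solves $u=\varepsilon|x|^{-N-2}+\Gamma*(u^p1_{B_1})$ below the supersolution $2\varepsilon|x|^{-N-2}$.

We do not decide convergence when (H) fails and $\Theta(\xi_*)\le2\pi$. Thus the least $m$ admitting a counterexample lies between $5$ and $100$. We also do not study the $O(|x|)$ rate of asymptotic symmetry considered in [1, 2, 13].

The usual monotonicity formula comes from multiplying (2) by $v'$. We use a nonlocal multiplier instead, in the spirit of the Zames–Falb multipliers of control theory [21]. We also use the classical counting of sign changes, as in Mallet-Paret–Smith [15] and in Schoenberg's theory of variation-diminishing kernels. König [11] recently applied the latter to the critical exponent.

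## 2. Preliminaries

The tools in this section are known in the scalar case; see [10, 12, 16, 17, 19]. We include proofs for systems.

Write $S=\sum_iu_i$ and $V=|U|^{p-1}$. Then $|U|\le S\le\sqrt d\,|U|$, and every linear combination $w$ of the $u_i$ solves $(-\Delta)^mw=Vw$. The fundamental solution is $\Gamma=c_0|x|^{-N}$, where
$$(c_0|\mathbb S^{n-1}|)^{-1}=2^{m-1}(m-1)!\prod_{j=1}^m(n-2j).$$
It satisfies
$$\Gamma*|x|^{-2m-\beta}=C_\beta|x|^{-\beta}\qquad(0<\beta<N). \tag{3}$$
Put $\tau=n+2m-pN>0$. Fix a radially nonincreasing $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{3/4}$.

We use two standard consequences of interior elliptic estimates. First, locally bounded families of solutions are precompact in $C^{2m}_{\rm loc}$. Second, if $(-\Delta)^mw=Vw$ and $|V|\le C|x|^{-2m}$, then
$$\sup_{r/2\le|x|\le2r}|w|\le C'r^{-n}\int_{r/4<|x|<4r}|w|. \tag{4}$$

Suppose that $U\in L^p_{\rm loc}(\mathbb R^n)$ is a solution off the origin and that $(-\Delta)^mU=F(U)+a\delta_0$ in distributions. Testing with $\Gamma(x-\cdot)\chi(\cdot/R)$ and letting $R\to\infty$ gives
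$$R^{-n}\int_{R/2<|y|<R}|U|\to0\quad\Longrightarrow\quad U=\Gamma*F(U)+a\Gamma. \tag{5}$$

**Lemma 1.** If $U\ge0$ is continuous off $0$ and $U=\Gamma*F(U)$, then $U$ is radial.

*Proof.* Each component is zero or positive, and we discard the zero ones. Fix $x_0\ne0$ and $0<r\le r_1<|x_0|$. Let $y^r$ be the inversion of $y$ in $\partial B_r(x_0)$, and put $U_r(y)=(r/|y-x_0|)^NU(y^r)$. The change of variables $z\mapsto z^r$, as in [12], gives for $y\in B_r(x_0)\setminus\{x_0,0^r\}$
$$U_r(y)-U(y)=\int_{B_r(x_0)}k_r(y,z)\Big[\Big(\frac r{|z-x_0|}\Big)^\tau F(U_r(z))-F(U(z))\Big]dz. \tag{6}$$
Here $k_r(y,z)=\Gamma(y-z)-(r/|z-x_0|)^N\Gamma(y-z^r)$ satisfies $0<k_r\le\Gamma(y-z)$.

Let $w_r=\sum_i(u_i-(U_r)_i)_+$ on $B_r(x_0)$. Each $F_i$ is nondecreasing in every variable, and $U$ is bounded on $B_{r_1}(x_0)$. Hence
$$F_i(U)-F_i(U_r)\le F_i(U)-F_i(\min(U,U_r))\le Cw_r.$$
By (6), $\|w_r\|_\infty\le C|\{w_r>0\}|^{2m/n}\|w_r\|_\infty$. So $w_r\equiv0$ whenever $\{w_r>0\}$ has small measure, and in particular for small $r$.

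The set of $r\in(0,r_1]$ with $w_r\equiv0$ is closed. It is also open. Indeed, if $w_r\equiv0$, then (6) and $\tau>0$ give $U_r>U$ componentwise, so $|\{w_{r'}>0\}|\to0$ as $r'\to r$. Therefore $U\le U_r$ in $B_r(x_0)$ for all $r<|x_0|$.

Take $x_0=Re$ with $|e|=1$ and $r=R-1/R$, and let $R\to\infty$. We obtain $U(y)\le U(y-2(y\cdot e)e)$ for $y\cdot e>0$. Since $e$ is arbitrary, $U$ is radial. ∎

**Lemma 2.** The only solution in $\mathbb R^n$ is $0$. A solution in $B_1^*$ satisfies $|U|\le C|x|^{-\gamma}$ in $B_{1/2}^*$. A solution in $\mathbb R^n\setminus\{0\}$ satisfies this bound everywhere.

*Proof.* Let $U$ be a solution in $\mathbb R^n$. Test the equation for $S$ with a high power of $\chi(\cdot/R)$. Hölder's inequality gives $\int_{B_R}|U|^p\le CR^{n-p\gamma}$, so (5) applies. By Lemma 1, $U$ is radial about every point. Hence it is constant, and so it is zero.

By scaling, the remaining claims follow from a universal bound on $|U(0)|$ for solutions in $\overline B_1$. If $|U_k(0)|\to\infty$, rescale $U_k$ at a maximum point of $(1-|x|)^\gamma|U_k|$, as in [17]. The limit is a nonzero solution in $\mathbb R^n$, a contradiction. ∎

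**Lemma 3.** Let $U$ be a solution in $B_1^*$. Assume that $\gamma\le N+2$, or that $(-\Delta)^{m-1}S\ge0$. Then $U\in L^p(B_{1/2})$ and $U=o(|x|^{-n/p})$. For $\rho\le1/2$,
$$U=\Gamma*(F(U)1_{B_\rho})+H_\rho+Z\quad\text{in }B_\rho^*,\qquad U=Z+o(|x|^{-N}), \tag{7}$$
where $H_\rho$ is bounded and $Z$ is a finite sum $\sum a_\alpha\partial^\alpha\Gamma$.

If $Z\ne0$, then $U$ has the expansion of Theorem 1(d). In particular, $Z=a\Gamma$ with $a\ge0$ if $p\ge n/(N+2)$, and $Z=0$ if $p\ge n/N$.

*Proof.* Suppose first that $z=(-\Delta)^{m-1}S\ge0$. Its spherical mean satisfies
$$|\mathbb S^{n-1}|r^{n-1}\bar z'(r)=\text{const}+\int_{r<|x|<1/2}VS.$$
If the integral diverged as $r\to0$, then $\bar z\to-\infty$. Hence $U\in L^p(B_{1/2})$.

Now suppose that $\gamma\le N+2$. For $\varepsilon\le1$ let $\phi_\varepsilon=1-(1+|x|^2/\varepsilon^2)^{-N/2}$. The subtracted function is a multiple of the standard bubble, so $(-\Delta)^m\phi_\varepsilon\le0$. Also $\phi_\varepsilon$ vanishes to exactly second order at $0$. Testing with $\phi_\varepsilon\chi\,(1-\chi(\cdot/\delta))$ gives
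$$\int_{\delta<|x|<1/2}|U|^p\phi_\varepsilon\le C+C_\varepsilon\delta^{2-2m}\int_{\delta/2<|x|<\delta}|U|,$$
with $C$ independent of $\varepsilon$ and $\delta$.

By Lemma 2, the last term is $O(\delta^{N+2-\gamma})$. If $\gamma=N+2$, this shows that $|x|^2|U|^p$ is integrable near $0$. Hölder's inequality and $p\gamma=n+2$ then show that the last term tends to $0$ in this case too. Letting $\delta\to0$ and then $\varepsilon\to0$ gives $U\in L^p(B_{1/2})$.

Lemma 2 and (4) now give $U=o(|x|^{-n/p})$. The distribution $(-\Delta)^mU-F(U)$ is supported at $0$. This yields the decomposition in (7), in which $Z$ is a locally integrable function because all other terms are. The potential in (7) is $o(|x|^{-N})$: use $F(U)=o(|x|^{-n})$ where $|y-x|<|x|/2$, and dominated convergence elsewhere.

If $Z\ne0$, its most singular homogeneous part is $|x|^{-N-k}Y(x/|x|)$, with $Y$ polynomial and $Y(-\theta)=(-1)^kY(\theta)$. Since $U\ge0$, we have $Y\ge0$, so $k$ is even. Since $U\in L^p$, we have $p(N+k)<n$. ∎

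**Lemma 4.** For each $\sigma\in(0,N)$ there is $\eta>0$ with the following property. If $U$ is as in Lemma 3, $U=O(|x|^{-\sigma})$, and $|U|\le\eta|x|^{-\gamma}$ near $0$, then $U$ is not singular.

*Proof.* By (7), $Z=0$. Fix $\beta\in(0,N)$ with $p\beta<2m$, and choose $\eta$ with $\eta^{p-1}\max(C_\beta,C_\sigma)\le1/2$. For small $\rho$,
$$|U|\le\eta^{p-1}\,\Gamma*(|x|^{-2m}|U|1_{B_\rho})+C|x|^{-\beta}\quad\text{in }B_\rho^*.$$
Iterating with (3) gives $|U|\le2C|x|^{-\beta}+2^{-k}C'|x|^{-\sigma}$ for every $k$. Thus $F(U)=O(|x|^{-p\beta})$, and (7) shows that $U$ is bounded. Elliptic regularity finishes the proof. ∎

## 3. The range $p\le n/N$

**Proof of Theorem 1(a) and (d).** By Lemma 3, it suffices to exclude $Z=0$. If $Z=0$, then $F(U)=O(|x|^{-pN})$ with $pN<n$. By (3) and (7), $U=O(|x|^{-\sigma})$ for some $\sigma\in(0,N)$. Since $N<\gamma$, Lemma 4 shows that $U$ is not singular. ∎

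**Proof of Theorem 1(b).** Here $\gamma=N$ and $Z=0$. For $t\ge t_0=\ln2$ put
$$\mu(t)=\max_{|x|=e^{-t}}|x|^N|U(x)|,\qquad M(t)=c_0\int_{|y|<e^{-t}}F(U)\,dy,\qquad g=|M|.$$
By Lemma 3, $\mu\to0$. The function $g$ is positive and nonincreasing, and $|g'|\le C\mu^p$.

Let $|x|=e^{-t}$. Since $1\le N\le n-2$, the mean of $\big||x|^N|x-y|^{-N}-1_{|y|<|x|}\big|$ over the sphere $|y|=e^{-s}$ is at most $Ce^{-|t-s|}$. Hence (7) gives
$$\big||x|^NU(x)-M(t)\big|\le C\int_{t_0}^\infty e^{-|t-s|}\mu(s)^p\,ds+Ce^{-t}. \tag{8}$$

We claim that the right side is $o(g)$. For bounded $f\ge0$ let $f^*(t)=\sup_{s\ge t_0}e^{-|t-s|/2}f(s)$. This operation is monotone, subadditive and idempotent. Since $\mu\to0$ and $\mu^*\ge ce^{-t/2}$, the right side of (8) is $o(\mu^*)$. Therefore $\mu\le Cg+\frac12\mu^*$ on $[t_0,\infty)$. It follows that $\mu^*\le2Cg^*$, and hence $g'=o(g^*)$.

Put $h=e^{t/2}g$. Since $g$ is nonincreasing, $g^*(t)=e^{-t/2}\max_{[t_0,t]}h$. If $h$ were bounded, then $U=O(|x|^{1/2-N})$, contradicting Lemma 4. So $h$ attains its running maximum at arbitrarily large times. At any such large time, $g^*=g$ and $h'=(\frac12+o(1))h>0$. Consequently $h$ is eventually increasing, and $g^*=g$ for large $t$. This proves the claim.

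Thus $|x|^NU=M+o(g)$. With $c_1=c_0|\mathbb S^{n-1}|$, this gives $M'=-c_1F(M)+o(g^p)$. Hence $g^{1-p}\sim(p-1)c_1t$, which means $g\sim(\kappa/t)^{N/2m}$.

Inserting this rate into (8) improves its right side to $O(g^p)$. Therefore $M'=-c_1F(M)+O(g^{2p-1})$. Since $F(M)$ is parallel to $M$, we get $(M/g)'=O(g^{2p-2})=O(t^{-2})$. So $M/g$ converges to some $\Lambda$. ∎

**Proof of Theorem 2(a).** By Lemmas 2 and 3 and (5), $U=\Gamma*F(U)+a\Gamma$ with $a\ge0$. If $U\not\equiv0$, Fatou's lemma gives
$$\liminf_{|x|\to\infty}|x|^NS\ge c_0\int_{\mathbb R^n}|U|^p>0.$$
Since $pN\le n$, the integral must then be infinite. So $|x|^NS\to\infty$, which contradicts Lemma 2 because $\gamma\ge N$. ∎

## 4. The blow-up rate and the direction for $p>n/N$

From now on $0<b<\gamma<N$. By Lemmas 1–3 and (5), every nonzero solution in $\mathbb R^n\setminus\{0\}$ satisfies $U=\Gamma*F(U)$, is radial and singular, and has $|U|>0$.

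Let $U$ be singular in $B_1^*$. A *blow-up* of $U$ is a limit of $r_k^\gamma U(r_k\,\cdot)$ with $r_k\to0$. By Lemma 2, blow-ups exist along subsequences and are solutions in $\mathbb R^n\setminus\{0\}$.

**The lower bound.** Let $\mu(r)=r^\gamma\max_{|x|=r}|U|$, and take $\eta$ from Lemma 4 with $\sigma=\gamma$. Then $\mu(r)>\eta$ for arbitrarily small $r$.

Suppose that $\mu(s_k)\to0$ with $s_k\to0$. Let $r_k$ be the least radius greater than $s_k$ with $\mu(r_k)=\eta$. Then $r_k\to0$, and a corresponding blow-up $U_0$ is nonzero. Since $|U_0|>0$, we must have $s_k/r_k\to0$. Hence $|U_0|\le\eta|x|^{-\gamma}$ in $B_1^*$. By Lemma 4, $U_0$ is not singular, a contradiction.

So $\liminf_{r\to0}\mu>0$. Since all blow-ups are radial, $|U|\ge c|x|^{-\gamma}$ near $0$.

**The direction.** We now have $S\asymp|x|^{-\gamma}$ and $V\asymp|x|^{-2m}$ near $0$. Write $T_Ew=\Gamma*(Vw1_E)$. Fix $i$ and $\varepsilon>0$, and put
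$$\ell=\liminf_{x\to0}u_i/S,\qquad w=u_i-(\ell-\varepsilon)S.$$
Choose a small $\rho$ with $w>0$ in $B_\rho^*$. By (7), $w=T_{B_\rho}w+h_w$ and $S=T_{B_\rho}S+h_S$, with $h_w$ and $h_S$ bounded.

Take $x_k\to0$ with $w(x_k)\le2\varepsilon S(x_k)$, and let $r_k=|x_k|$. In what follows $k$ is large, and the constants are independent of $\varepsilon$ and $k$. Evaluating the formula for $w$ at $x_k$ gives
$$\int_{B_\rho}(r_k+|y|)^{-N}Vw\,dy\le C\varepsilon r_k^{-\gamma}.$$
By (4), it follows that $w\le C\varepsilon r_k^{-\gamma}$ for $r_k/2\le|y|\le2r_k$. Use the pointwise bound on this annulus and the integral bound outside it. For $|x|\ge r_k$ we get
$$T_{B_{r_k}}w\le C\varepsilon r_k^{b}|x|^{-N},\qquad T_{B_{r_k}}S\ge cr_k^{b}|x|^{-N}.$$
For $|x|\le r_k$ we get
$$T_{B_\rho\setminus B_{r_k}}w+h_w\le C\varepsilon r_k^{-\gamma},\qquad T_{B_\rho\setminus B_{r_k}}S+h_S\ge cr_k^{-\gamma}.$$

Let $W=w-(C/c)\varepsilon S$ and $A=\{r_l\le|x|\le r_k\}$, where $r_l<r_k$. The four inequalities give $W\le T_AW$ and $S>T_AS$ on $A$. If $\vartheta=\max_AW/S$ were positive, then at a maximum point
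$$\vartheta S=W\le\vartheta\,T_AS<\vartheta S,$$
which is impossible. So $W\le0$ on $A$. Letting $l\to\infty$ gives $\limsup u_i/S\le\ell+(C/c)\varepsilon$. Hence $U/S$ converges, and so $U/|U|\to\Lambda$ for some $\Lambda$.

## 5. A nonlocal multiplier

**Proposition 5.** Assume (H), and let $v>0$ be a bounded solution of (2) on $\mathbb R$. Then the limits $v(\pm\infty)$ exist and belong to $\{0,L\}$, and $v',\dots,v^{(2m)}$ tend to $0$ at $\pm\infty$. If the two limits are equal, then $v$ is constant.

*Proof.* For $i=0,1,2,3$ let $J_i=\{0\le j<m:\ j\equiv i \bmod 4\}$. By (H), the intervals $(b_j,\gamma_j)$ with $j\in J_i$ are pairwise disjoint. The integral formula for $\theta_j$ therefore gives, for $\xi>0$,
$$\sum_{j\in J_i}\theta_j(\xi)<\frac\pi2,\qquad\text{and so}\qquad 0<\Theta(\xi)<2\pi. \tag{9}$$
Define
$$A_1(\lambda)=\prod_{j\in J_2}(\gamma_j+\lambda)\prod_{j\in J_3}(b_j-\lambda),\qquad A_2(\lambda)=\prod_{j\in J_2}(b_j+\lambda)\prod_{j\in J_3}(\gamma_j-\lambda),$$
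and let $\Psi(\lambda)=\lambda A_1(\lambda)/A_2(\lambda)$.

*Step 1: a convexity inequality.* The poles of $\Psi$ are simple, so
$$\Psi(\lambda)=\lambda+\text{const}-\sum_{k\in J_2}\frac{\alpha_k}{b_k+\lambda}-\sum_{k\in J_3}\frac{\alpha_k}{\gamma_k-\lambda}.$$
For $k\in J_2$,
$$\alpha_k=b_k(\gamma-b)\prod_{j\in J_2\setminus\{k\}}\frac{\gamma_j-b_k}{b_j-b_k}\prod_{j\in J_3}\frac{b_j+b_k}{\gamma_j+b_k}.$$
For $k\in J_3$,
$$\alpha_k=\gamma_k(\gamma-b)\prod_{j\in J_3\setminus\{k\}}\frac{b_j-\gamma_k}{\gamma_j-\gamma_k}\prod_{j\in J_2}\frac{\gamma_j+\gamma_k}{b_j+\gamma_k}.$$
By disjointness of the intervals, all $\alpha_k\ge0$.

For $a>0$, the operators $(a\pm\partial)^{-1}$ act on bounded functions by convolution with nonnegative exponential kernels. Since $\Psi(0)=0$, we obtain
$$\Psi(\partial)h(t)=h'(t)+\int_{\mathbb R}\big(h(t)-h(t-s)\big)\nu(s)\,ds,$$
where $\nu\ge0$ decays exponentially. Hence, for every convex $C^1$ function $\Phi$,
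$$\Phi'(v)\,\Psi(\partial)v\ge\Psi(\partial)[\Phi(v)]. \tag{10}$$
The same formula shows that $\int_{-R}^R\Psi(\partial)h\,dt$ is $O(1)$ as $R\to\infty$ if $h$ is bounded, and is $o(1)$ if $h(\pm\infty)=0$.

*Step 2: a sign in Fourier space.* Let $Q_1=PA_2$ and $Q_2=\lambda A_1$. Then
$$\overline{Q_1(i\xi)}\,Q_2(i\xi)=i\xi\prod_{j\in J_2\cup J_3}(\gamma_j^2+\xi^2)(b_j^2+\xi^2)\prod_{j\in J_0\cup J_1}(\gamma_j-i\xi)(b_j+i\xi).$$
The last product has argument $\sum_{J_0\cup J_1}\theta_j(\xi)$. By (9), this argument lies in $(0,\pi)$ for $\xi>0$. Its derivative at $\xi=0$ is positive. So the real part of the displayed expression is $-\xi^2E(\xi)$, where $E$ is an even polynomial that is positive on $\mathbb R$. Thus $E\ge c>0$. By Plancherel's theorem, for real $\varphi\in C_c^\infty(\mathbb R)$,
$$\int Q_1(\partial)\varphi\cdot Q_2(\partial)\varphi\,dt\le-c\int\varphi'^2\,dt. \tag{11}$$

*Step 3: conclusion.* Since $P$ has no imaginary roots, $v=P(\partial)^{-1}v^p$. Hence $v$ has bounded derivatives up to order $2m+1$. It is smooth because it is positive.

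Let $\ell\in\{0,L\}$, $y=A_2(\partial)^{-1}(v-\ell)$ and $D=\deg Q_1$. Then $y$ has bounded derivatives up to order $D+1$, and
$$Q_1(\partial)y=v^p-\ell^p,\qquad Q_2(\partial)y=\Psi(\partial)v.$$
Apply (11) to $y$ times a cutoff that equals $1$ on $[-R,R]$ and vanishes outside $[-R-1,R+1]$. Apply (10) with $\Phi(v)=\int_\ell^v(s^p-\ell^p)\,ds$. Together they give
$$c\int_{-R}^Ry'^2\,dt\le-\int_{-R}^R\Psi(\partial)[\Phi(v)]\,dt+C\sup_{R\le|t|\le R+1}\sum_{k=0}^D|y^{(k)}|^2. \tag{12}$$

The right side is bounded, so $y'\in L^2(\mathbb R)$. By interpolation, $y^{(k)}\to0$ at $\pm\infty$ for $1\le k\le D$. Hence $v',\dots,v^{(2m)}\to0$, and (2) gives $v^p-P(0)v\to0$. So $v(\pm\infty)$ exist and belong to $\{0,L\}$.

If the two limits agree, take $\ell$ to be their common value. Then $y$ and $\Phi(v)$ tend to $0$ at $\pm\infty$, so the right side of (12) tends to $0$. Thus $y'\equiv0$, and $v$ is constant. ∎

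**End of the proof of Theorem 1(c).** By Section 4, every blow-up has the form $\Lambda|x|^{-\gamma}v(-\ln|x|)$, where $v$ solves (2) and $0<\inf v\le\sup v<\infty$. Under (H), Proposition 5 gives $v\equiv L$. Hence $|x|^\gamma U\to L\Lambda$. ∎

## 6. Proof of Theorem 2(b) and (c)

**Proportionality.** Let $U\not\equiv0$ be a solution in $\mathbb R^n\setminus\{0\}$. By Section 4, it is radial, and $u_i/S\to\ell_i$ at $0$ with $\sum\ell_i=1$.

For $c>\ell_i$, the function $z=(u_i-cS)_+$ vanishes near $0$ and satisfies $z\le\Gamma*(Vz)$. Since $\gamma(p+1)>n$, Lemma 2 gives $\int VSz<\infty$. Since $S=\Gamma*(VS)$, Tonelli's theorem gives
$$\int VS\;\Gamma*(Vz)=\int VSz.$$
So $z=\Gamma*(Vz)$ almost everywhere. As $z$ vanishes near $0$, this forces $z\equiv0$. Thus $u_i\le\ell_iS$ for all $i$, and summing over $i$ shows that equality holds.

**Existence of $u_*$.** We combine the Kelvin transform with a Pohozaev identity, as in [3, 8]. Now $0<\tau<2m$. It suffices to find a continuous $w\ge0$ with
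$$w=\Gamma*(|x|^{-\tau}w^p),\qquad w(0)=1, \tag{13}$$
because we can then take $u_*(x)=|x|^{-N}w(x/|x|^2)$.

Consider the convex set of continuous, radially nonincreasing $w:\overline B_R\to[0,1]$ with $w(0)=1$. For such $w$ put
$$f=|x|^{-\tau}w^p1_{B_R},\qquad \psi=\Gamma*f,\qquad \varepsilon=1-\psi(0).$$
The function $\psi$ is radially nonincreasing. Also, $f$ is bounded in $L^q$ for some $q>n/2m$. So $w\mapsto(\varepsilon+\psi)_+$ is a continuous compact self-map of this set, and Schauder's theorem gives a fixed point $w$.

Symmetrizing the double integral gives
$$\int f\,x\cdot\nabla\psi=-\frac N2\int f\psi=-\frac N2\int f\,(w-\varepsilon).$$
On the other hand, integrating by parts and dropping the nonnegative boundary term gives
$$\int f\,x\cdot\nabla\psi=\frac1{p+1}\int_{B_R}|x|^{-\tau}x\cdot\nabla w^{p+1}\ge-\frac{n-\tau}{p+1}\int fw.$$
Since $\frac N2-\frac{n-\tau}{p+1}=\frac\tau{2(p+1)}>0$, we conclude that $\varepsilon>0$.

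By monotonicity, $w\ge\psi\ge c|x|^{2m-\tau}w^p$. Hence $w\le C|x|^{-b}$, uniformly in $R$. It follows that $\varepsilon\le CR^{-b}$ and $f\le C\min(|x|^{-\tau},|x|^{-2m-b})$. As $R\to\infty$, Helly's theorem and dominated convergence yield a solution of (13). This proves (b).

**Classification under (H).** We use a standard fact about linear ODEs; see [9, Chapter X].

> **(A)** Suppose that $P(\partial)z=q(t)z$, that $z\not\equiv0$, and that $q\to q_\infty$ exponentially at one end of $\mathbb R$. Then there is a nonzero solution $z^0$ of $P(\partial)z^0=q_\infty z^0$, formed from characteristic roots with a common real part $\alpha$, such that $z-z^0$ and its first $2m-1$ derivatives are $o(e^{\alpha t})$ at that end.

Let $v\not\equiv L$ be the profile of a nonzero scalar solution $u$. By Theorem 1(c) and Proposition 5, $v(+\infty)=L$ and $v(-\infty)=0$. Both equilibria of (2) are hyperbolic; for $L$, this holds because (9) excludes $P(i\xi)=pP(0)$. So the convergence is exponential at both ends.

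By (A), $v\sim ce^{b_jt}$ at $-\infty$ for some $j$. The identity $u=\Gamma*u^p$ gives $u\ge c|x|^{-N}$ at infinity, so $j=0$. After a translation in $t$, which corresponds to rescaling $u$, we have $v\sim e^{bt}$.

It remains to show that two such profiles $v_1,v_2$ coincide. Suppose that $z=v_1-v_2\not\equiv0$. Then $P(\partial)z=qz$ with $q>0$, and $q$ tends exponentially to $0$ at $-\infty$ and to $pP(0)$ at $+\infty$. By (A), $z\sim ce^{b_jt}$ at $-\infty$, with $c\ne0$ and $j\ge1$.

List the roots of $P$ as $\lambda_1,\dots,\lambda_{2m}$, with $\lambda_{2m}=b_j$. Put
$$z_0=z,\qquad z_k=z_{k-1}'-\lambda_kz_{k-1},\qquad\text{so that}\quad z_{2m}=(-1)^mqz_0.$$
When no entry vanishes, let $\Sigma(t)$ be the number of sign changes in $(z_0,\dots,z_{2m})$. Then $\Sigma\equiv m\pmod2$.

The function $\Sigma$ is nonincreasing, by the following argument (compare [15]). The $z_k$ never all vanish at the same time. Read the sequence cyclically, using $z_{2m}=(-1)^mqz_0$. Suppose that at time $t_1$ a maximal block of $l\ge1$ zeros precedes an entry $z_k\ne0$. For $1\le i\le l$, the entry $z_{k-i}(t)$ is asymptotic to a positive multiple of $z_k(t_1)(t-t_1)^i$. So $l$ sign changes are lost as $t$ passes $t_1$, and at most one is gained at the other end of the block.

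Near $-\infty$, we have $z_k\sim c\prod_{i\le k}(b_j-\lambda_i)\,e^{b_jt}$ for $k<2m$. So $(z_0,\dots,z_{2m-1})$ has $\#\{i:\lambda_i>b_j\}=m-1-j$ sign changes. Hence $\Sigma\le m-1$ there. By parity and monotonicity,
$$\Sigma\le m-2\quad\text{wherever it is defined}. \tag{14}$$

Near $+\infty$, apply (A); here $\alpha<0$ because $z\to0$. The modulus $|P(\alpha+i\xi)|$ is strictly increasing in $|\xi|$. So the only characteristic roots with real part $\alpha$ are a single $\lambda=\alpha+i\xi$ with $\xi\ge0$ and its conjugate. Therefore, for some $c\ne0$ and $l\ge0$,
$$z_k=t^le^{\alpha t}\Big(\operatorname{Re}\Big[ce^{i\xi t}\prod_{h\le k}(\lambda-\lambda_h)\Big]+o(1)\Big),\qquad0\le k\le2m.$$
If $\xi=0$, then eventually $\Sigma=\#\{h:\lambda_h>\alpha\}\ge m$.

If $\xi>0$, each $\arg(\lambda-\lambda_h)$ lies in $(0,\pi)$, and their sum is a multiple of $\pi$. Choose times $t\to\infty$, spaced by $2\pi/\xi$, at which none of the real parts above vanishes. At these times, eventually,
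$$\Sigma=\frac1\pi\sum_h\arg(\lambda-\lambda_h)\ge\frac1\pi\sum_h\arg(i\xi-\lambda_h)=m-\frac{\Theta(\xi)}\pi>m-2,$$
by (9). Both cases contradict (14). This proves (c). ∎

## 7. Proof of Theorem 3

We work with real functions on the circle $\mathbb T=\mathbb R/2\pi\mathbb Z$. Write $\hat h(k)$ for Fourier coefficients and $\langle h\rangle=\hat h(0)$. For $\omega>0$ let
$$K_\omega=P(0)\,P(\omega\partial_s)^{-1},\qquad G(\xi)=\frac{P(0)}{P(i\xi)}=|G(\xi)|e^{i\Theta(\xi)}.$$
The operator $K_\omega$ multiplies $e^{iks}$ by $G(k\omega)$. It is a product of $2m$ operators $(1+a\partial)^{-1}$ with real $a\ne0$. Its convolution kernel is therefore positive and bounded, locally uniformly in $\omega$. If $v=K_\omega v^p$, then $Lv(\omega t)$ solves (2).

We allow an unknown shift $R_\phi h=h(\cdot-\phi)$ and consider $v=R_\phi K_\omega v^p$. A degree argument will produce a nonconstant solution with $\phi=2\pi$.

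Let $\mathcal Z$ be the set of continuous $g\not\equiv0$ with mean zero that are nonnegative on some arc and nonpositive on the complementary arc.

**Lemma 6.** Let $g\in\mathcal Z$.

(i) $\hat g(1)$ lies in an open half-plane that is bounded by a line through $0$ and depends only on the arc.

(ii) $K_\omega g$ has exactly two zeros, and both are simple.

*Proof.* (i) If $g\ge0$ on $[s_0-a,s_0+a]$ and $g\le0$ elsewhere, then
$$\int g\cos(s-s_0)\,ds=\int g\,\big(\cos(s-s_0)-\cos a\big)\,ds>0.$$

(ii) Let $y+ay'=g$, where $g\ge0$ on $[s_1,s_2]$ and $g\le0$ on $[s_2,s_1+2\pi]$. By reflection we may assume $a>0$. Then $e^{s/a}y$ is nondecreasing on the first interval and nonincreasing on the second.

Since $y\not\equiv0$ has mean zero, it follows that $y(s_1)<0<y(s_2)$. Thus $y\in\mathcal Z$, and $y$ does not vanish at the endpoints of the arcs of $g$. The zero set of $y$ consists of two closed intervals, possibly points, and every zero of $y$ can serve as an endpoint of its own arcs.

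Apply this to the next factor, $z+a'z'=y$. It shows that $z$ and $y$ have no common zero. So the zeros of $z$ are simple, and there are exactly two. Since $K_\omega$ has at least two factors, (ii) follows. ∎

**The fixed point problem.** Let $X=\{w\in C^2(\mathbb T):\hat w(1)=1\}$. Let $\mathcal U\subset X$ be the open set of functions with exactly two critical points, both nondegenerate. If $w\in\overline{\mathcal U}$, then $w'\in\mathcal Z$.

For $\varepsilon\in[0,1]$ and $w\in\overline{\mathcal U}$ with $v:=1+\varepsilon w\ge0$, put
$$f_\varepsilon(w)=\frac{(1+\varepsilon w)^p-1}\varepsilon,\qquad f_0(w)=pw,\qquad \varrho=\widehat{f_\varepsilon(w)}(1).$$
The functions $w'$ and $f_\varepsilon(w)'=pv^{p-1}w'$ belong to $\mathcal Z$ with the same arcs. By Lemma 6(i), $\varrho\notin(-\infty,0]$. Hence
$$\phi=\Theta(\omega)+\operatorname{Arg}\varrho,\qquad |\operatorname{Arg}\varrho|<\pi,$$
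is a continuous function of $(\varepsilon,w,\omega)$.

Let $\Pi$ be the projection that removes the Fourier modes $\pm1$. Consider the system
$$w=2\cos s+\Pi R_\phi K_\omega f_\varepsilon(w),\qquad |G(\omega)|\,|\varrho|=1. \tag{15}$$
The first Fourier coefficient of $R_\phi K_\omega f_\varepsilon(w)$ is $|G(\omega)||\varrho|$. So (15) implies
$$w=R_\phi K_\omega f_\varepsilon(w),\qquad v=R_\phi K_\omega v^p. \tag{16}$$

**The case $\varepsilon=0$.** Here $\varrho=p$, so the second equation of (15) gives $\omega=\xi_*$. Thus $\phi=\Theta(\xi_*)>2\pi$.

We have $pG(0)\ne1$, and $p|G(k\xi_*)|<1$ for $|k|\ge2$. So $I-pR_\phi K_{\xi_*}$ is invertible on the range of $\Pi$, and $(2\cos s,\xi_*)$ is the only solution. The second equation does not involve $w$ and has a simple zero in $\omega$. The Leray–Schauder index of this solution is therefore $\pm1$.

**A priori bounds.** Consider solutions of (15) with $\varepsilon>0$, $w\in\overline{\mathcal U}$, $v\ge0$ and $\phi\ge2\pi$.

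1. We have $\Theta(\omega)>\pi$. Since $\Theta$ tends to $0$ at $0$ and at $\infty$, the frequency $\omega$ stays in a compact subset of $(0,\infty)$.

2. By (16) and Jensen's inequality, $\langle v\rangle=\langle v^p\rangle\ge\langle v\rangle^p$. Hence $\langle v^p\rangle=\langle v\rangle\le1$, and (16) gives $0<v\le C$. Also $\varepsilon=\hat v(1)<\langle v\rangle\le1$.

3. Differentiating (16) gives $w'=R_\phi K_\omega(pv^{p-1}w')$. By Lemma 6(ii), $w\in\mathcal U$.

4. The same identity gives $\|w''\|_\infty\le C\|w'\|_\infty$. If $\|w'\|_\infty$ were unbounded over these solutions, a sequence $w'/\|w'\|_\infty$ would converge uniformly to some $g\in\mathcal Z$ with $\hat g(1)=0$. This contradicts Lemma 6(i). Moreover, $w$ vanishes somewhere, because $\langle v\rangle=\langle v^p\rangle$. So $\|w\|_{C^2}<C_1$ for a constant $C_1$, which we take larger than $\|2\cos\|_{C^2}$.

**The degree argument.** Let
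$$\mathcal O=\{(\varepsilon,w,\omega)\in[0,1]\times\mathcal U\times(0,\infty):\ 1+\varepsilon w>0,\ \ \phi>2\pi,\ \ \|w\|_{C^2}<C_1\}.$$
This is a bounded, relatively open subset of $[0,1]\times X\times\mathbb R$, on which $\omega$ is bounded away from $0$. On $\overline{\mathcal O}$, the map $R_\phi K_\omega f_\varepsilon(w)$ is continuous into $L^2$ and bounded in $C^3$. So it is continuous and compact into $C^2$, and the Leray–Schauder degree applies to (15).

The degree is $\pm1$ at $\varepsilon=0$. By bound 2, there is no solution at $\varepsilon=1$. By homotopy invariance, (15) has a solution on the relative boundary of $\mathcal O$. This solution has $\varepsilon>0$, since the solution at $\varepsilon=0$ lies in $\mathcal O$. By bounds 2–4, the only condition defining $\mathcal O$ that it can violate is $\phi>2\pi$. Hence $\phi=2\pi$.

Thus $v=K_\omega v^p$, with $v>0$ and $\hat v(1)=\varepsilon\ne0$. This gives the required nonconstant periodic solution of (2). By Section 4, the corresponding $u$ equals $\Gamma*u^p$. For $j<m$, the function $(-\Delta)^ju$ is therefore a Riesz potential of $u^p$, and so it is positive.

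**Case (a).** Here $b$ and $\gamma$ are fixed, and $\xi_*$ is determined by
$$\prod_{j=0}^{m-1}\Big(1+\frac{\xi_*^2}{b_j^2}\Big)\Big(1+\frac{\xi_*^2}{\gamma_j^2}\Big)=\Big(1+\frac{2m}\gamma\Big)^2.$$
The infinite product converges for each fixed $\xi$, so $\xi_*\to\infty$ as $m\to\infty$. The factor $j=0$ alone shows that $\xi_*=O(\sqrt m)$. Uniformly for $x\in[b,\gamma]$, it follows that
$$\sum_{j=0}^{m-1}\frac{\xi_*}{\xi_*^2+(x+2j)^2}=\frac12\Big(\arctan\frac{x+2m}{\xi_*}-\arctan\frac x{\xi_*}\Big)+O(\xi_*^{-1})\to\frac\pi4.$$
Integrating over $[b,\gamma]$ gives $\Theta(\xi_*)\to\frac\pi4(\gamma-b)$. This limit exceeds $2\pi$, because $\gamma-b=2\gamma-N>8$.

**Case (b).** Here $\gamma=200$ and $b=20$. The number $\zeta=\xi_*/2$ satisfies
$$\Big(\sum_{k=10}^{109}+\sum_{k=100}^{199}\Big)\ln\Big(1+\frac{\zeta^2}{k^2}\Big)=\ln4=1.3862\ldots$$
By convexity, the corresponding sum of $k^{-2}$ is at most
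$$\frac1{9.5}-\frac1{109.5}+\frac1{99.5}-\frac1{199.5}<0.1012.$$
Since $3.7^2\cdot0.1012<1.386$, we get $\zeta>3.7$. At $\zeta=5$, the inequality $\ln(1+x)\ge\frac45x$ on $[0,\frac14]$ shows that the first sum alone is at least $20(\frac1{10}-\frac1{110})>\ln4$. So $\zeta<5$.

Next,
$$\Theta(\xi_*)=\sum_{k=10}^{99}\arctan\frac\zeta k-\sum_{k=110}^{199}\arctan\frac\zeta k.$$
The trapezoid and midpoint inequalities give
$$\sum_{k=10}^{99}\frac1k\ge\ln10+0.045>2.34,\qquad \sum_{k=110}^{199}\frac1k\le\ln\frac{199.5}{109.5}<0.6,\qquad \frac13\sum_{k\ge10}\frac1{k^3}\le\frac1{6\cdot9.5^2}<0.002.$$
Using $x-x^3/3\le\arctan x\le x$ for $x\ge0$, and $3.7<\zeta<5$, we obtain
$$\Theta(\xi_*)\ge1.74\,\zeta-0.002\,\zeta^3>6.33>2\pi.$$
This completes the proof of Theorem 3. ∎

The Corollary follows from Theorems 1(c) and 3(a), since $\Lambda u$ solves (1) whenever $u$ is a scalar solution.

## References

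1. J. H. Andrade, J. M. do Ó, *Qualitative properties for solutions to subcritical fourth order systems*, arXiv:2009.02402. Our comparisons refer to this preprint.
2. J. H. Andrade, J. Wei, *Asymptotics for positive singular solutions to subcritical sixth order equations*, Nonlinear Anal. 255 (2025), 113757. The conjecture is stated in the introduction of arXiv:2210.15102.
3. W. Ao, H. Chan, A. DelaTorre, M. A. Fontelos, M. d. M. González, J. Wei, *On higher dimensional singularities for the fractional Yamabe problem: a non-local Mazzeo–Pacard program*, arXiv:1802.07973.
4. P. Aviles, *Local behavior of solutions of some elliptic equations*, Comm. Math. Phys. 108 (1987).
5. G. Caristi, E. Mitidieri, R. Soranzo, *Isolated singularities of polyharmonic equations*, Atti Sem. Mat. Fis. Univ. Modena 46 (1998).
6. M. Ghergu, S. Kim, H. Shahgholian, *Isolated singularities for semilinear elliptic systems with power-law nonlinearity*, Anal. PDE 13 (2020).
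7. B. Gidas, J. Spruck, *Global and local behavior of positive solutions of nonlinear elliptic equations*, Comm. Pure Appl. Math. 34 (1981).
8. Z. Guo, J. Wei, F. Zhou, *Singular radial entire solutions and weak solutions with prescribed singular set for a biharmonic equation*, J. Differential Equations 263 (2017).
9. P. Hartman, *Ordinary Differential Equations*, Wiley, 1964.
10. X. Huang, Y. Li, H. Yang, *Super polyharmonic property and asymptotic behavior of solutions to the higher order Hardy–Hénon equation near isolated singularities*, arXiv:2210.04619.
11. T. König, *Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation*, arXiv:2612.02331.
12. Y. Y. Li, *Remark on some conformally invariant integral equations: the method of moving spheres*, J. Eur. Math. Soc. 6 (2004).
13. Yimei Li, *The local behavior of positive solutions for higher order equation with isolated singularity*, arXiv:2106.01547.
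14. P.-L. Lions, *Isolated singularities in semilinear problems*, J. Differential Equations 38 (1980).
15. J. Mallet-Paret, H. L. Smith, *The Poincaré–Bendixson theorem for monotone cyclic feedback systems*, J. Dynam. Differential Equations 2 (1990).
16. Q. A. Ngô, D. Ye, *Existence and non-existence results for the higher order Hardy–Hénon equations revisited*, J. Math. Pures Appl. 163 (2022).
17. P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, I*, Duke Math. J. 139 (2007).
18. R. Soranzo, *Isolated singularities of positive solutions of a superlinear biharmonic equation*, Potential Anal. 6 (1997).
19. J. Wei, X. Xu, *Classification of solutions of higher order conformally invariant equations*, Math. Ann. 313 (1999).
20. H. Yang, *Asymptotic behavior of positive solutions to a nonlinear biharmonic equation near isolated singularities*, arXiv:1812.06555.
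21. G. Zames, P. L. Falb, *Stability conditions for systems with monotone and slope-restricted nonlinearities*, SIAM J. Control 6 (1968).
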